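\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\C{\mathbb{C}}
\def\O{\mathcal{O}}
\def\I{\mathcal{I}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\coker}{coker}

\title[A regularity bound by adjoint divisors]{A bound for Castelnuovo-Mumford regularity by adjoint divisors, and varieties of maximal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subseteq\P^r$ be a non-degenerate smooth complex projective variety of dimension $n\ge2$, codimension $e$, and degree $d$. We show that each adjoint divisor $K_X+(n+1-i)H$, $i\ge 2$, lowers the regularity bound $d-e+1$ predicted by Eisenbud and Goto by the minimum of $e$ and its number of sections, up to an error $c_n=23(n+1)^{2\lfloor\sqrt n\rfloor+2}$. In particular, $\reg(X)\le d-\frac43(e-1)+c_n$ unless $X$ is a scroll over a curve. We also prove the Eisenbud-Goto bound for scrolls over curves of any genus. For $n\ge3$ and $e\ge 3c_n+4$, we deduce the Eisenbud-Goto bound together with a classification of the varieties attaining it.
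\end{abstract}

\maketitle

\section{Introduction}

All varieties are defined over $\C$. Let $X\subseteq\P^r$ be a non-degenerate smooth projective variety of dimension $n\ge 2$, codimension $e\ge1$, and degree $d$, with hyperplane section $H$. Its \emph{Castelnuovo-Mumford regularity} $\reg(X)$ is the least $k$ such that $H^j(\P^r,\I_X(k-j))=0$ for all $j>0$. The smooth case of the Eisenbud-Goto conjecture \cite{EG} predicts that
\begin{equation}\label{EG}
\reg(X)\le d-e+1 .
\end{equation}
Our first result shows that, in large codimension, a much stronger bound holds as soon as the adjoint divisors of $X$ have many sections. Put
$$
h_i:=h^0\big(X,\O_X(K_X+(n+1-i)H)\big),\qquad c_n:=23\,(n+1)^{2\lfloor\sqrt n\rfloor+2}.
$$

\begin{theoremalpha}\label{thmA}
For every integer $m\ge2$, we have
$$
\reg(X)\le d-e-\sum_{i=2}^m\min\{e,h_i\}+(m-1)c_n .
$$
\end{theoremalpha}

For example, if $X$ has positive geometric genus, then $h_i\ge e$ for $i\le n$, so $\reg(X)\le d-ne+(n-1)c_n$.

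Theorem \ref{thmA} is sharp up to the value of $c_n$. Let $Y\subseteq\P^r$ be a smooth rational normal scroll of dimension $n+1$ with ruling $R$ and a directrix line $L$, and let $X\in|mH+bR|$ be smooth, with $b\ge1$. Then $d=me+b$ and $h_m=e-1+b$. Since $\I_X$ has the quotient $\O_L(-m-b)$, we get $\reg(X)\ge d-me+m$.

A \emph{scroll} will mean a projective bundle over a smooth curve, embedded so that its fibers are linear spaces. For all other varieties, adjunction theory bounds $h_2$ from below.

\begin{corollaryalpha}\label{corB}
If $X$ is not a scroll, then $\reg(X)\le d-\frac43(e-1)+c_n$.
\end{corollaryalpha}

The coefficient $\frac43$ is optimal for surfaces, since $\P^1\times\P^1$ embedded by $\O(2,a)$ has $d=4a$ and $e=3a$.

\medskip

We recall the earlier work. Gruson-Lazarsfeld-Peskine \cite{GLP} proved (\ref{EG}) for curves and classified the curves attaining it. Noma \cite{No1} showed that, apart from some linearly normal curves, the bound drops by $\min\{g,e-1\}$ for a curve of genus $g$. The case $m=2$ of Theorem \ref{thmA} is a higher-dimensional analogue of his theorem. Lazarsfeld \cite{L1} proved (\ref{EG}) for smooth surfaces. His method was applied to threefolds in $\P^r$, $r\ge9$, by Ran \cite{Ran}, and Kwak \cite{Kw1,Kw2} obtained (\ref{EG}) up to an additive constant for $n\le 6$. In arbitrary dimension, Kwak-Park \cite{KP} proved that $\reg(\O_X)\le d-e$, and that $\reg(X)\le n(d-2)+1$ when $e\ge2$, following earlier bounds in \cite{BM,BEL}. Rathmann \cite{Rat} gave bounds in terms of the Hilbert polynomial. For singular varieties, (\ref{EG}) is false \cite{MP}.

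For scrolls, (\ref{EG}) was stated by Bertin \cite{Be}. Niu-Park \cite{NP} observed that her proof works only in genus zero, and proved $\reg(X)\le d-e+1+g(e-1)$ in genus $g$. We remove the extra term and determine when equality holds. Call a line $L\subseteq\P^r$ \emph{extremal} if $\I_X$ has a quotient isomorphic to $\O_L(-(d-e+1))$. If $L\not\subseteq X$, this says that $X\cap L$ has length $d-e+1$.

\begin{theoremalpha}\label{thmC}
Let $X$ be a scroll over a curve of genus $g$.
\begin{enumerate}
\item[$(a)$] $\reg(X)\le d-e+1$.
\item[$(b)$] For $n\ge3$, equality holds if and only if $g=0$ and either $d\le e+2$ or $X$ has an extremal line.
\end{enumerate}
\end{theoremalpha}

Together, these results extend the theorem of Gruson-Lazarsfeld-Peskine, including its boundary case, to varieties of large codimension. In that range they solve the problem of classifying varieties of maximal regularity, which is raised in the introduction of \cite{KP}.

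\begin{theoremalpha}\label{thmD}
Assume that $n\ge3$ and $e\ge3c_n+4$. Then $\reg(X)\le d-e+1$. Equality holds if and only if $X$ is a scroll over $\P^1$ and either $d\le e+2$ or $X$ has an extremal line.
\end{theoremalpha}

We do not prove (\ref{EG}) for all smooth varieties: non-scrolls of codimension less than $3c_n+4$ are not covered. The size of $c_n$ comes from the lengths of the fibers of a generic projection, which can be exponential in $\sqrt n$ (see \cite{BE1}).

\medskip

The proof of Theorem \ref{thmA} starts from the vector bundle $E$ that Lazarsfeld attaches to a generic projection $X\to\P^{n+1}$. Its first Chern class bounds $\reg(X)$. Adjoint forms give sections of negative twists of $E^*$, and if these span a subbundle, then dividing by it lowers the first Chern class. The difficulty is to show that they have large rank at \emph{every} point of $\P^{n+1}$. We bound this rank by that of a residue pairing on a special finite linear section of $X$, and we prove a general position theorem for such sections.

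Section \ref{secprelim} contains four preliminary lemmas. Theorem \ref{thmA} and Corollary \ref{corB} are proved in Section \ref{secadj}, and Theorems \ref{thmC} and \ref{thmD} in Section \ref{secscroll}.

\section{Preliminaries}\label{secprelim}

Put $V:=H^0(\P^r,\O(1))$, and fix a countable algebraically closed field $\Bbbk\subseteq\C$ over which $X\subseteq\P^r$ is defined. A point of a variety is \emph{generic} over a countable field if it lies in no proper closed subset defined over the algebraic closure of that field.

\subsection{Regular vector bundles}
The following observation is due to Lazarsfeld \cite{L1}.

\begin{lemma}\label{dual}
Let $Q$ be a $0$-regular vector bundle on a projective space. Then $c_1(Q)\ge0$, and $\wedge^jQ^*$ is $c_1(Q)$-regular for every $j$.
\end{lemma}

\begin{proof}
The bundle $Q$ is globally generated, and its exterior powers are $0$-regular \cite[Section 1.8]{L2}. Now use $\wedge^jQ^*\simeq\wedge^{\rank Q-j}Q\otimes\det Q^*$.
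\end{proof}

\subsection{Fibers of a generic projection}
Choose an $(n+2)$-dimensional subspace $V_0\subseteq V$ that is generic over $\Bbbk$. Let $\Lambda\subseteq\P^r$ be its zero locus and $\pi\colon X\to\P^{n+1}$ the associated finite morphism. Put
$$
\ell:=(n+1)^{\lfloor\sqrt n\rfloor+1},
$$
so that $c_n=23\ell^2$ and $\ell\ge(n+1)^2$. The proof of the next lemma adapts Mather's argument \cite{Ma}; see also \cite{BE2}.

\begin{lemma}\label{fibers}
For every $y\in\P^{n+1}$, the Hilbert-Samuel multiplicities of the ideals $\mathfrak m_y\O_{X,x}$, $x\in\pi^{-1}(y)$, have sum at most $\ell$. In particular, $\pi^{-1}(y)$ has length at most $\ell$.
\end{lemma}

\begin{proof}
Let $A$ be a finite product of rings of the form $\C[t]/(t^M)$. We claim that the scheme-theoretic image of any morphism $\operatorname{Spec}A\to\pi^{-1}(y)$ has length at most $n+1$.

Choose a basis $w,f_0,\dots,f_n$ of $V_0$ that is generic in $V^{n+2}$ over $\Bbbk$ and has $w(y)\ne0$. Dividing by $w$, we regard $V$ as a space of functions on $X_w:=X\setminus\{w=0\}$. Consider the variety of pairs $(f,\gamma)$, with $f\in V^{n+1}$ and $\gamma\colon\operatorname{Spec}A\to X_w$, such that $\gamma^*f\in\C^{n+1}$ and the algebra $B:=\gamma^*\O(X_w)$ has dimension at least $n+2$. If the claim fails, this variety dominates $V^{n+1}$. By generic smoothness, it then has a point $(f,\gamma)$ at which every $\dot f\in V^{n+1}$ lifts to a tangent vector. That is, there is $\dot\gamma\in\gamma^*T_X\simeq A^n$ with
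$$
\gamma^*\dot f+df(\dot\gamma)\in\C^{n+1}.
$$
Hence the image of $\C^{n+1}$ in $\coker(df\colon A^n\to A^{n+1})$ is stable under multiplication by $\gamma^*V$, and is therefore a $B$-module. By the theory of elementary divisors, this cokernel surjects onto $A$, and a general vector of $\C^{n+1}$ maps to a unit. Thus $\dim B\le n+1$, a contradiction.

By the claim, $\pi^{-1}(y)$ has at most $n+1$ points. Let $x$ be one of them and $\mathfrak a:=\mathfrak m_y\O_{X,x}$. Suppose that an arc at $x$ has $\ord\mathfrak m_x=\mu$ and $\ord\mathfrak a>(n+1)\mu$. Its truncation modulo $t^{(n+1)\mu+1}$ maps to the fiber and has image of length at least $n+2$, which is impossible. So $\mathfrak m_x^{n+1}$ lies in the integral closure $\overline{\mathfrak a}$.

Let $c:=\dim\ker d\pi_x$. At a given point of $X$, having a kernel of this dimension is a condition of codimension $c(c+1)$ on $V_0$, so $c(c+1)\le n$. In suitable local coordinates,
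$$
\overline{\mathfrak a}\supseteq(x_1^{n+1},\dots,x_c^{n+1},x_{c+1},\dots,x_n).
$$
Hence $\mathfrak a$ has multiplicity at most $(n+1)^{\lfloor\sqrt n\rfloor}$.
\end{proof}

\subsection{Non-birational centers}
We call $z\in\P^r$ a \emph{center} if the projection of $X$ from $z$ is not birational onto its image. Since $X$ is not a cone, this projection is generically finite. The centers form a constructible set defined over $\Bbbk$. They were studied by B.~Segre and by Noma \cite{No2}, and we include a proof of the one fact we need.

\begin{lemma}\label{centers}
If $e\ge2$, the set of centers has dimension at most one.
\end{lemma}

\begin{proof}
Let $z$ be a general point of an irreducible $c$-dimensional variety $\mathcal C$ of centers, and let $x\in X$ be general. The line through $z$ and $x$ contains another general point $x'$ of $X$. Write $\mathbb T$ for embedded tangent spaces. As $x$ and $x'$ have the same image under the projection, $\mathbb T_{x'}X\subseteq\langle z,\mathbb T_xX\rangle$. Moving $z$ and $x'$ with $x$ fixed, we find
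$$
\mathbb T_z\mathcal C\subseteq\langle x,\mathbb T_{x'}X\rangle\subseteq\langle z,\mathbb T_xX\rangle\simeq\P^{n+1}.
$$
So the projection of $X$ from $\mathbb T_z\mathcal C$ has $c$-dimensional general fibers, and this $\P^{n+1}$ is tangent to $X$ along the fiber through $x$. By Zak's theorem on tangencies \cite{Z}, a proper linear subspace of dimension $n+1$ is tangent to $X$ along a set of dimension at most one.
\end{proof}

\subsection{Doubly transitive configurations}
A \emph{circuit} is a minimal linearly dependent set of points in a projective space. The \emph{rank} of a set of points is the dimension of the vector space that they span.

\begin{lemma}\label{design}
Let $\Gamma$ be a finite set of points in a projective space. Suppose that a doubly transitive group of permutations of $\Gamma$ takes circuits to circuits. If $\Gamma$ contains a circuit with $q$ points, then $\Gamma$ has rank less than $q^3$.
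\end{lemma}

\begin{proof}
We use the following theorem of Dvir-Saraf-Wigderson \cite[Corollary 1.4]{DSW}. Suppose that a complex matrix has $\gamma$ columns, at most $q$ nonzero entries in each row, and at least $k$ in each column, and that the supports of any two columns share at most $t$ rows. Then its rank is at least $\gamma-\gamma tq(q-1)/k$.

Let $\gamma=|\Gamma|$, and take as rows the linear relations given by the translates of the circuit. By double transitivity, each point lies in the same number $k$ of translates and each pair in the same number $t$, where $t(\gamma-1)=k(q-1)$. Hence $\Gamma$ has rank at most $q(q-1)^2\gamma/(\gamma-1)<q^3$.
\end{proof}

\section{A regularity bound by adjoint divisors}\label{secadj}

We first reduce Theorem \ref{thmA} to a pointwise rank estimate, and then prove that estimate.

\subsection{The kernel bundle}
Fix $m\ge2$, put $T:=\max\{\ell,m\}$, and write $V=V_0\oplus W$. By Lemma \ref{fibers}, there is an exact sequence on $\P^{n+1}$
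\begin{equation}\label{kernel}
0\longrightarrow E\longrightarrow F:=\bigoplus_{j=0}^TS^jW\otimes\O(-j)\longrightarrow\pi_*\O_X\longrightarrow0 .
\end{equation}
The sheaf $E$ is locally free, because $\pi_*\O_X$ is Cohen-Macaulay of codimension one.

For $2\le i\le T$, let $F_{>i}$ be the sum of the terms of $F$ with $j>i$, and let $\rho_i$ be its rank. Let $r_i$ be the minimum, over all $y\in\P^{n+1}$, of the rank of the evaluation map
$$
H^0(E^*(-i-1))\longrightarrow E^*(-i-1)\otimes\C(y).
$$
Clearly $r_2\ge r_3\ge\cdots$. The image of $E\otimes\C(y)$ in $F\otimes\C(y)$ has codimension at most $\ell$, and $F_{>i}^*(-i-1)$ is globally generated. Thus
\begin{equation}\label{trivial}
r_i\ge\rho_i-\ell .
\end{equation}

\begin{lemma}\label{peel}
$\displaystyle\reg(X)\le d-e+T+\sum_{i=2}^T(\rho_i-r_i+n+1)$.
\end{lemma}

\begin{proof}
We have $H^0(E(1))=0$ since $X$ is non-degenerate, and $H^1(E)=0$ since $X$ is connected. For $2\le j\le n$, Kodaira vanishing gives $H^j(E(1-j))=H^{j-1}(\O_X(1-j))=0$. As in \cite{L1}, Serre duality shows that $E^*(-2)$ is $0$-regular. By (\ref{kernel}),
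$$
c_1(E^*(-2))=d+\sum_{j=0}^T(j-2)\dim S^jW=d-e-1+\sum_{i=2}^T\rho_i .
$$

Put $m_i:=\max\{0,r_i-n-1\}$ and $m_{T+1}:=0$. We construct a subbundle
$$
G=\bigoplus_{i=2}^T\O(i-1)^{\oplus(m_i-m_{i+1})}\subseteq E^*(-2)
$$
one summand at a time, in decreasing order of $i$. Suppose that the subbundle constructed so far has rank less than $m_i$. Then the maps $\O(i-1)\to E^*(-2)$ span a space of dimension at least $n+2$ in each fiber of the quotient. A general such map therefore vanishes nowhere in the quotient, and gives the next summand.

The bundle $Q:=E^*(-2)/G$ is $0$-regular, with $c_1(Q)=c_1(E^*(-2))-\sum m_i$. By Lemma \ref{dual} and the sequence $0\to Q^*\to E(2)\to G^*\to0$, the bundle $E$ is $k$-regular for $k=c_1(Q)+T+1$. Then (\ref{kernel}) shows that $X$ is $(k-1)$-normal and that $\O_X$ is $(k-1)$-regular. Hence $\reg(X)\le k$.
\end{proof}

The main point of this section is the following estimate.

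\begin{proposition}\label{rank}
For $2\le i\le T$, we have
$$
r_i\ge\rho_i+\min\{e,h_i\}-3\ell-(4n+4)^3 .
$$
\end{proposition}

If $e<\ell+(4n+4)^3$, this follows from (\ref{trivial}). Until the end of its proof, we therefore assume that
\begin{equation}\label{large}
e\ge\ell+(4n+4)^3,
\end{equation}
and we fix $i$ and an arbitrary point $y\in\P^{n+1}$.

\subsection{A residue pairing}
Choose a basis $u_1,\dots,u_n,v,w$ of $V_0$ such that $u_1,\dots,u_n,v$ vanish at $y$, and which is generic over $\Bbbk(V_0,y)$ among such bases. Write $u=(u_1,\dots,u_n)$, and let $\lambda\subseteq\P^{n+1}$ be the line $u=0$. Then
$$
X\cap\{u=0\}=Z\sqcup\Gamma,
$$
where $Z$ is supported over $y$ and $\Gamma$ is a generic fiber of
$$
f=(u_1:\dots:u_n:v)\colon X\dashrightarrow\P^n .
$$
The scheme $\Gamma$ is finite and reduced, and neither $v$ nor $w$ vanishes on it. The $u_j$ generate a reduction of each $\mathfrak m_y\O_{X,x}$, so $Z$ has length at most $\ell$ by Lemma \ref{fibers}.

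The sequence (\ref{kernel}) stays exact on $\lambda$, and $H^0(E(1)|_\lambda)=0$ because $E^*(-2)$ is globally generated. So $Z\sqcup\Gamma$ spans the linear space $\{u=0\}\simeq\P^e$, and
\begin{equation}\label{span}
\rank\Gamma\ge e+1-\ell .
\end{equation}

For $\eta\in H^0(X,K_X+nH)$ and $p\in\Gamma$, let $\Res_p\eta$ be the residue at $p$ of the rational $n$-form $\eta/(u_1\cdots u_n)$. It is nonzero exactly when $\eta(p)\ne0$. Put $P:=H^0(X,K_X+(n+1-i)H)$, and define
$$
\beta\colon P\times S^{i-1}V\longrightarrow\C,\qquad\beta(\varphi,s):=\sum_{p\in\Gamma}\Res_p(\varphi s)\,\frac wv(p).
$$

\begin{lemma}\label{residue}
The evaluation map of $E^*(-i-1)$ at $y$ has rank at least $\rho_i+\rank\beta-2\ell$.
\end{lemma}

\begin{proof}
The dual of (\ref{kernel}) is
$$
0\longrightarrow F^*\longrightarrow E^*\longrightarrow\pi_*\omega_X(n+2)\longrightarrow0 .
$$
So each $\varphi\in P$ lifts to a map $\widetilde\varphi\colon E\to\O(-i-1)$, which we view as a rational map on $F$. For $s\in S^{i-1}V=H^0(F(i-1))$, we obtain a rational section $\widetilde\varphi(s)$ of $\O(-2)\simeq\omega_{\P^{n+1}}(n)$. At $p\in\Gamma$, the map $\pi$ is an immersion transverse to $\lambda$. Along the corresponding branch of $\pi(X)$, the section $\widetilde\varphi(s)$ has at most a simple pole, with Poincar\'e residue $\varphi s$.

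Suppose that $s$ vanishes on $Z$. Then $s$ is a section of $E(i-1)|_\lambda$ near $y$, so $\widetilde\varphi(s)|_\lambda$ is regular at $y$. Identify $\O_\lambda(-2)$ with $\omega_\lambda$ by adjunction using $u$, and put $\tau:=v/w$. A rational differential on $\lambda$ is determined by its polar parts. Hence, up to a fixed sign,
$$
\widetilde\varphi(s)|_\lambda=\sum_{p\in\Gamma}\Res_p(\varphi s)\,\frac{d\tau}{\tau-\tau(p)} .
$$
The value of the right side at $y$ is $-\beta(\varphi,s)\,d\tau$.

The map $E\otimes\C(y)\to F_{>i}\otimes\C(y)$ has rank at least $\rho_i-\ell$. The forms $s$ vanishing on $Z$ have codimension at most $\ell$, and their values in $E\otimes\C(y)$ lie in the kernel of this map. By the computation above, the functionals $\widetilde\varphi(y)$ have rank at least $\rank\beta-\ell$ on that kernel. Adding the two ranks gives the lemma.
\end{proof}

\subsection{General position}
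Let $\Lambda_y\subseteq\P^r$ be the linear space $u=v=0$. It contains $\Lambda$ as a hyperplane. By Lemma \ref{centers}, the centers and the lines joining two of them sweep out a set of dimension at most $3\le n+1$, which misses $\Lambda$. Hence $\Lambda_y$ contains at most one center, and such a center does not lie on $\Lambda$.

If $\Lambda_y$ contains a center $z$, let $V'\subseteq V$ be the space of forms vanishing at $z$, and let $\Bbbk'$ be the algebraic closure of $\Bbbk(z)$. Otherwise put $V':=V$ and $\Bbbk':=\Bbbk$. Let $\psi\colon X\dashrightarrow X'$ be the map onto the image of $X$ given by $V'$, and let $D$ be its degree. Then $f$ factors through $\psi$, and $\Gamma\to\Gamma':=\psi(\Gamma)$ is $D$-to-one. The points of $\Gamma'$ are smooth points of $X'$, and $\rank\Gamma'\ge e-\ell$ by (\ref{span}).

The subspace $V_0$ is generic, and the bases adapted to $y$ have codimension $n+1$ among all its bases. So $\Bbbk(u,v,w)$ has transcendence degree at least $(n+2)(r+1)-(n+1)$ over $\Bbbk$. A center has transcendence degree at most one. In both cases, we conclude that
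\begin{equation}\label{generic}
\begin{gathered}
(u,v,w)\text{ lies on no }\Bbbk'\text{-subvariety of }(V')^{n+1}\times V\\
\text{of codimension greater than }n+1 .
\end{gathered}
\end{equation}

The next lemma rests on the classical irreducibility of the double point locus, which goes back to Franchetta.

\begin{lemma}\label{transitive}
The monodromy group of $f$ is doubly transitive on $\Gamma'$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the $\P^1$-bundle of secant and tangent lines over the blow-up of $X\times X$ along the diagonal, and let $\sigma\colon\Sigma\to\P^r$ be the natural map. Its image has dimension at least $n+3$. Otherwise $X$ would project isomorphically into $\P^{n+2}$. This is impossible for $n\ge3$ by Zak's theorem on linear normality, and for $n=2$, $e\ge4$ by Severi's theorem; see \cite{Z}.

By Bertini's theorem \cite[Theorem 3.3.1]{L2} and generic smoothness, $\sigma^{-1}(\Lambda)$ is irreducible of dimension $n-1$, and is cut out transversally by its $n+2$ equations. Thus $\sigma^{-1}(\Lambda_y)$ is smooth of dimension $n$ along $\sigma^{-1}(\Lambda)$, and exactly one of its components contains $\sigma^{-1}(\Lambda)$.

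Consider a monodromy orbit of ordered pairs of points of $\Gamma$ with distinct images in $\Gamma'$. It corresponds to an irreducible $n$-dimensional family of pairs $x\ne x'$ with $f(x)=f(x')$. The line through $x$ and $x'$ meets $\Lambda_y$ in one point, so the family gives an irreducible $n$-dimensional closed subset $\Sigma'\subseteq\sigma^{-1}(\Lambda_y)$. If $\sigma(\Sigma')$ were a point, it would be a center in $\Lambda_y$, and we would have $\psi(x)=\psi(x')$. So $\sigma(\Sigma')$ meets the hyperplane $\Lambda$ of $\Lambda_y$. Then $\Sigma'\cap\sigma^{-1}(\Lambda)$ has dimension at least $n-1$, which forces $\Sigma'\supseteq\sigma^{-1}(\Lambda)$. Hence $\Sigma'$ is unique, and so is the orbit.
\end{proof}

\begin{lemma}\label{position}
\begin{enumerate}
\item[$(1)$] If $p_1,\dots,p_k\in\Gamma'$ are linearly independent, then $p_j$ is a generic point of $X'$ over $\Bbbk'(p_1,\dots,p_{j-1})$ for at least $k-n-1$ indices $j$.
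\item[$(2)$] Every set of at most $e-n-2$ points of $\Gamma'$ is linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Vanishing at $p_1,\dots,p_k$ imposes $nk$ conditions on $u\in(V')^n$. By (\ref{generic}), the field $\Bbbk'(p_1,\dots,p_k)$ has transcendence degree at least $nk-n-1$ over $\Bbbk'$. This gives (1).

(2) Let $p_0,\dots,p_k$ be a circuit in $\Gamma'$. Represent its points by vectors with sum zero, scaled by a generic common factor. This tuple is a generic point of a $\Bbbk'$-variety of dimension at least $nk-n$, by the proof of (1). Let $\widehat T_j\subseteq(V')^*$ be the affine tangent space of $X'$ at $p_j$. The tangent space of that variety lies in the kernel of the sum map $\bigoplus\widehat T_j\to(V')^*$. Therefore
$$
\dim\sum\widehat T_j\le(k+1)(n+1)-(nk-n)=k+2n+1 .
$$
On the other hand, the projection of the non-degenerate variety $X'$ from a subspace of codimension at least two is non-constant. So each index provided by (1) raises $\dim(\widehat T_1+\dots+\widehat T_j)$ by at least two, unless the preceding sum already has codimension at most one. We obtain
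$$
\min\{n+e-1,\ 2(k-n-1)\}\le k+2n+1 .
$$
Thus the circuit has at most $4n+4$ points or at least $e-n-1$ points.

Since $\Gamma$ is a generic fiber of $f$, monodromy preserves the circuits of $\Gamma'$. In the first case, Lemmas \ref{design} and \ref{transitive} give $\rank\Gamma'<(4n+4)^3$. This contradicts (\ref{large}), as $\rank\Gamma'\ge e-\ell$.
\end{proof}

\subsection{The rank of the pairing}
We treat the cases $D<i$ and $D\ge i$ separately. The first includes the case that $\Lambda_y$ contains no center.

\begin{lemma}\label{smallD}
If $D<i$, then $\rank\beta\ge\min\{h_i,\ e-\ell-n-1\}$.
\end{l}

\begin{proof}
We keep $u$, $w$ and $\Gamma$ fixed and specialize $v$. Let $K$ be the algebraic closure of $\Bbbk'(u,w)$, and let $\mathcal Y\subseteq V'$ be the smallest closed cone over $K$ that contains $v$. It is irreducible, and has codimension at most $n+1$ by (\ref{generic}). For $v'\in\mathcal Y$, let $\beta_{v'}$ be given by the formula for $\beta$ with $v'$ in place of $v$. The points of $\Gamma$ are defined over $K$, so the entries of $\beta_{v'}$ are homogeneous rational functions on $\mathcal Y$ defined over $K$. Hence $\rank\beta$ is the generic rank of $\beta_{v'}$.

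Choose $k:=e-\ell$ points of $\Gamma'$. The forms in $\mathcal Y$ vanishing at them form a cone of codimension at most $k+n+1$ in $V'$. Let $v_0$ be a general point of a component of this cone, and let $J$ be its zero set in $\Gamma'$. Every form in the component vanishes on $J$. Since $k+n+2\le e-n-2$, Lemma \ref{position}(2) shows that $k\le|J|\le k+n+1$ and that $J$ is linearly independent.

Put $\mu:=\min\{h_i,k-n-1\}$, and choose a point of $\Gamma$ over each point of $J$. By Lemma \ref{position}(1), these points impose at least $\mu$ conditions on $P$. So there are points $p_1,\dots,p_\mu$ among them and sections $\varphi_1,\dots,\varphi_\mu\in P$ such that $\varphi_a(p_b)\ne0$ exactly when $a=b$.

There is a form $s_b\in S^{i-1}V$ that is nonzero at $p_b$ and vanishes at every other point of $\Gamma$ over $J$. Indeed, one linear form in $V'$ handles $J\setminus\{\psi(p_b)\}$, and $D-1\le i-2$ further linear forms handle the other points over $\psi(p_b)$.

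The function $(v'/w)(p_b)\,\beta_{v'}(\varphi_a,s_b)$ on $\mathcal Y$ is now regular at $v_0$, where it takes the value $\Res_{p_b}(\varphi_as_b)$. These values form an invertible diagonal matrix. Hence the generic rank of $\beta_{v'}$ is at least $\mu$.
\end{proof}

\begin{lemma}\label{largeD}
If $D\ge i$, then $\rank\beta\ge e-\ell-1$.
\end{lemma}

\begin{proof}
Here $\Lambda_y$ contains a center and $V=V'\oplus\C w$. So $x:=w/v$ generates $\C(X)$ over $\C(X')$. Let $x=x_1,x_2,\dots,x_D$ be its conjugates, and put
$$
\xi:=\sum_{\substack{I\subseteq\{2,\dots,D\}\\|I|=i-1}}\ \prod_{j\in I}\frac1{x-x_j}\ \in\C(X).
$$
By Lagrange interpolation, the trace of $\xi x^{i-1}$ to $\C(X')$ equals $\binom Di$.

Let $X''$ be a smooth projective model of $X'$ on which the map to $\P^n$ is a morphism, and let $H''$ be the pullback of a hyperplane. For $\eta\in H^0(X'',K_{X''}+nH'')$, consider the rational section
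$$
\varphi_\eta:=\xi\,v^{1-i}\,\psi^*\eta
$$
of $K_X+(n+1-i)H$. We claim that it is regular along every prime divisor $\Theta\subseteq X$.

The expression $\xi v^{1-i}$ does not change if $v$ is replaced by another nonzero form in $\langle u,v\rangle$. As these forms have finitely many common zeros on $X$, we may assume that $v$ does not vanish on $\Theta$. Let $\kappa$ be the ramification index of $\ord_\Theta$ over $\C(X')$. On a model over $X''$ on which $\Theta$ dominates a divisor, one sees that $\psi^*\eta$ vanishes to order at least $\kappa-1$ along $\Theta$.

Extend $\ord_\Theta$ to a Galois closure. Suppose that $\ord(x_j-x)>0$ for some $j\ge2$, and let $\iota$ be the embedding of $\C(X)$ over $\C(X')$ with $\iota(x)=x_j$. The ring $\O_{X,\Theta}$ is a localization of $\C[V'/v,\,x]$. Therefore
$$
\ord(\iota(h)-h)\ge\ord(x_j-x)>0\qquad\text{for all }h\in\O_{X,\Theta}.
$$
So $\iota$ preserves the valuation and induces the identity on the residue field. Ramification is tame in characteristic zero. Hence there are at most $\kappa-1$ such embeddings, and each multiplies a uniformizer $t$ by a nontrivial root of unity modulo higher order terms. Taking $h=t$ gives $\ord(x_j-x)\le1$. Thus $\xi$ has a pole of order at most $\kappa-1$ along $\Theta$. This proves the claim, so $\varphi_\eta\in P$.

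For $s\in V'$, summing over the fibers of $\Gamma\to\Gamma'$ gives
$$
\beta(\varphi_\eta,sw^{i-2})=\binom Di\sum_{q\in\Gamma'}\Res_q(\eta)\,\frac sv(q).
$$
Let $C\subseteq X''$ be the smooth connected curve $u_1=\dots=u_{n-1}=0$. By Kawamata-Viehweg vanishing, $H^0(K_{X''}+nH'')$ surjects onto $H^0(C,K_C+\Gamma')$. So the vectors $(\Res_q\eta)_{q\in\Gamma'}$ are all the vectors with sum zero. The sum above therefore vanishes for all $\eta$ only if $s/v$ is constant on $\Gamma'$. Hence $\rank\beta\ge\rank\Gamma'-1\ge e-\ell-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rank}]
By Lemmas \ref{smallD} and \ref{largeD}, we have $\rank\beta\ge\min\{e,h_i\}-\ell-n-1$ for every $y$. Now apply Lemma \ref{residue}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
In Lemma \ref{peel}, use Proposition \ref{rank} for $i\le m$ and (\ref{trivial}) for $i>m$. This gives the asserted inequality with error term
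$$
T+(T-1)(\ell+n+1)+(m-1)\big(2\ell+(4n+4)^3\big).
$$
Since $T\le(m-1)\ell$, $\ell\ge(n+1)^2$ and $n\ge2$, this is at most
\[
(m-1)\big(\ell^2+(n+4)\ell+64(n+1)^3\big)\le(m-1)\Big(1+\frac23+\frac{64}3\Big)\ell^2=(m-1)c_n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
By Theorem \ref{thmA} with $m=2$, it suffices to show that $h_2\ge(e-4)/3$. We may assume that $e\ge5$. The divisor $K_X+(n-1)H$ is base point free unless $X$ is a linear space, a quadric, a Veronese surface, or a scroll \cite[Theorem 1.4]{Io}. All of these are excluded.

Let $S$ be a general surface section of $X$, with sectional genus $g$ and $\chi:=\chi(\O_S)$. By Kodaira vanishing and Riemann-Roch,
$$
h_2\ge p:=h^0(S,K_S+H)=\chi+g-1 .
$$
If $S$ is not birationally ruled, then $\chi\ge0$ and $K_S\cdot H\ge0$, so $p\ge d/2>e/2$.

Otherwise $\chi\le1$, and $K_S^2\le8\chi+1\le4\chi+5$. From
$$
0\le(K_S+H)^2=K_S^2+4g-4-d
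$$
we get $d\le4p+5$. Riemann-Roch and Clifford's theorem on a curve section give $d\ge e+1+\min\{e,g\}$, and $g\ge p$. Hence either $p\ge e$ or $e+1+p\le4p+5$, as required.
\end{proof}

\section{A sharp regularity bound for scrolls}\label{secscroll}

In this section, $t\colon X=\P(\mathcal E)\to C$ is a scroll over a curve of genus $g$. Let
$$
M:=\ker(V\otimes\O_C\longrightarrow\mathcal E),
$$
a bundle of rank $e+1$ and degree $-d$. As in \cite{GLP,Be,NP}, we start from a linear presentation of a line bundle pulled back from $C$. We then control the homology of the resulting Koszul complex by applying Lemma \ref{dual} on the rulings.

\subsection{A Koszul complex}

\begin{proposition}\label{koszul}
If $A$ is a line bundle on $C$ with $H^1(\wedge^2M\otimes A)=0$, then $\reg(X)\le h^0(A)$.
\end{proposition}

\begin{proof}
Put $\nu:=h^0(A)$ and $B:=H^0(M\otimes A)$. The contraction $\wedge^2M\otimes V^*\to M$ is surjective, so $H^1(M\otimes A)=0$. In $C\times\P^r$, the variety $X$ is resolved by the Koszul complex of $M\boxtimes\O(-1)\to\O$. Twisting by $A$ and pushing forward, we obtain an exact sequence
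$$
B\otimes\O_{\P^r}(-1)\longrightarrow H^0(A)\otimes\O_{\P^r}\longrightarrow t^*A\longrightarrow0 .
$$
In particular $\nu\ge2$, since $X$ is not a linear space.

Thus $X=\P(t^*A)$ is the zero scheme in $\Pi:=\P^r\times\P^{\nu-1}$ of a map $B\otimes\O(-1,-1)\to\O$. The Koszul complex of this map has terms $\mathcal K_i=\wedge^iB\otimes\O(-i,-i)$. Its homology sheaves are $\wedge^i\mathcal G$, where
$$
\mathcal G:=\ker\big(B\otimes\O_X(-1,-1)\longrightarrow N^*_{X/\Pi}\big)
$$
is the excess bundle.

For $i\ge1$, the line bundle $\O(k-i,-i)$ has cohomology only if $i\ge\nu$. It then has cohomology only in degree $\nu-1$ or $\nu-1+r$, and the latter requires $i\ge k+r+1$. Hence
\begin{equation}\label{terms}
H^j(\mathcal K_i(k,0))=0\qquad\text{for }j\ge i\ge1\text{ and }k+j-i\ge\nu-1 .
\end{equation}

Let $R\simeq\P^{n-1}$ be a ruling. The bundle $N_{X/\Pi}|_R(-1)$ is an extension of
$$
N_{X/\P^r}|_R(-1)\simeq\O_R^{\oplus(e+1)}/\O_R(-1)
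$$
by $\O_R(-1)^{\oplus(\nu-1)}$. It is therefore $1$-regular of degree $2-\nu$. Its cokernel in $B^*\otimes\O_R$, which is $\mathcal G^*|_R(-1)$, is then $0$-regular of degree $\nu-2$. By Lemma \ref{dual}, $\wedge^i\mathcal G|_R$ is $(\nu-2+i)$-regular. So $R^jt_*(\wedge^i\mathcal G(k,0))=0$ for $j\ge i\ge1$ and $k\ge\nu-2$. As $C$ is a curve,
\begin{equation}\label{homology}
H^j(\wedge^i\mathcal G(k,0))=0\qquad\text{for }j>i\ge1\text{ and }k\ge\nu-2 .
\end{equation}

Chasing through the complex shows that $H^j(\I_{X/\Pi}(k,0))=0$, provided that $H^{j+i-1}(\mathcal K_i(k,0))$ and $H^{j+i}(\wedge^i\mathcal G(k,0))$ vanish for all $i\ge1$. By (\ref{terms}) and (\ref{homology}), this applies to $(j,k)=(1,\nu-1)$ and $(2,\nu-2)$. So $X$ is $(\nu-1)$-normal and $H^1(\O_X(\nu-2))=0$. Finally, $H^j(\O_X(k))=0$ for $j\ge2$ and $k>-n$, because $X$ is a scroll.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}$(a)$]
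A general curve section $C_0\subseteq\P^{e+1}$ of $X$ maps isomorphically to $C$, and $M\simeq\Omega_{\P^{e+1}}(1)|_{C_0}$. Let $x_1,\dots,x_e$ be general points of $C_0$; they are general points of $X$. As in \cite{GLP}, evaluating linear forms at these points gives an exact sequence
\begin{equation}\label{inner}
0\longrightarrow\O_{C_0}\Big(-H+\sum x_j\Big)\longrightarrow M\longrightarrow\bigoplus_{j=1}^e\O_{C_0}(-x_j)\longrightarrow0 .
\end{equation}
So $\wedge^2M$ is filtered by line bundles of degree at least $-(d-e+1)$. A general line bundle $A$ of degree $g+d-e$ then has $H^1(\wedge^2M\otimes A)=0$ and $h^0(A)=d-e+1$. Apply Proposition \ref{koszul}.
\end{proof}

\subsection{Scrolls of maximal regularity}
From now on $n\ge3$. Two rulings are disjoint, so $e\ge n-1\ge2$.

\begin{proposition}\label{irrational}
If $g\ge1$, then $\reg(X)\le d-e$.
\end{proposition}

\begin{proof}
Let $A$ be a general line bundle of degree $g+d-e-1$, so that $h^0(A)=d-e$. For $a<b$, let $M_{ab}\subseteq M$ be the preimage of $\O(-x_a)\oplus\O(-x_b)$ in (\ref{inner}). It has rank $3$ and degree $-(d-e+2)$. The map $\bigoplus\wedge^2M_{ab}\to\wedge^2M$ is surjective. By Proposition \ref{koszul}, it suffices to show that $H^1(\wedge^2M_{ab}\otimes A)=0$.

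This group is dual to $H^0(M_{ab}\otimes A')$, where $A':=\omega_C\otimes A^{-1}\otimes\det M_{ab}^*$ is a general line bundle of degree $g+1$. The system $|A'|$ is a base point free pencil, and its general member is a general divisor of degree $g+1\ge2$. Let $s_0,s_1$ be a general basis of $H^0(A')$. A nonzero section of $M_{ab}\otimes A'$ is a relation $v_0s_0+v_1s_1=0$, where $v_0,v_1\in V$ are nonzero forms vanishing at the $e-2$ points $x_j$ with $j\ne a,b$. Then $v_0$ vanishes on the rulings over the zeros of $s_1$.

But the forms vanishing on two rulings make up a space of dimension $e+1-n\le e-2$, and no nonzero form in this space vanishes at $e-2$ general points of $X$. This is a contradiction.
\end{proof}

\begin{proposition}\label{rational}
If $g=0$, $d\ge e+3$, and $\reg(X)=d-e+1$, then $X$ has an extremal line.
\end{proposition}

\begin{proof}
The bundle $M$ is a sum of line bundles of negative degree. Let $\O(-a)$ and $\O(-b)$, with $a\ge b$, be the two most negative summands. Proposition \ref{koszul} with $A=\O(a+b-1)$ gives $\reg(X)\le a+b\le d-e+1$. Hence
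$$
M=\O(-a)\oplus\O(-b)\oplus\O(-1)^{\oplus(e-1)},\qquad a+b=d-e+1\ge4 .
$$
Since $\O_X$ is $1$-regular, $X$ is not $k$-normal for $k:=a+b-2$.

Let $\mathcal F$ be the quotient of $V\otimes\O_{\P^1}$ by all the summands $\O(-1)$ of $M$, so that $X\subseteq Y:=\P(\mathcal F)$. The bundle $\mathcal F$ is globally generated with $H^0(\mathcal F)=V$, so $S^kV\to H^0(S^k\mathcal F)$ is surjective. Therefore
\begin{equation}\label{nonzero}
H^1(\mathcal N)\ne0,\qquad\text{where }\mathcal N:=\ker(S^k\mathcal F\to S^k\mathcal E).
\end{equation}

Suppose first that $b=1$. Then $X$ is a divisor of class $H+aR$ on $Y$, where $R$ is a ruling of $Y$ and $a\ge3$. A trivial summand of $\mathcal F$ would give a section of $Y$ that is contracted in $\P^r$ and has intersection number $a$ with $X$. This is impossible because $X$ is embedded. So $\mathcal F$ is ample, and $Y$ is embedded in $\P^r$. As $\mathcal N=S^{a-2}\mathcal F\otimes\O(-a)$, (\ref{nonzero}) shows that $\mathcal F$ has a summand $\O(1)$. It defines a line $L\subseteq Y$, and $\I_X$ surjects onto $\O_Y(-X)|_L=\O_L(-a-1)$. So $L$ is extremal.

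Now suppose that $b\ge2$, and write $\mathcal F=\O^{\oplus c}\oplus\mathcal F^+$ with $\mathcal F^+$ ample. We claim that $c\ge2$. The sheaf $\mathcal N$ is the cokernel of the Koszul map
$$
S^{k-2}\mathcal F\otimes\O(-a-b)\longrightarrow S^{k-1}\mathcal F\otimes\big(\O(-a)\oplus\O(-b)\big).
$$
Since $k\ge a$, the bundle $S^{k-1}\mathcal F^+\otimes(\O(-a)\oplus\O(-b))$ has no $H^1$. This excludes $c=0$. If $c=1$, filter $\mathcal N$ by the degree in $\mathcal F^+$. Each graded piece is a quotient of that bundle or of some $S^j\mathcal F^+\otimes\mathcal N_0$. Here $\mathcal N_0$ is the cokernel of the Koszul map $\O(-a-b)\to\O(-a)\oplus\O(-b)$ of the two binary forms that define $\O(-a)\oplus\O(-b)\to\mathcal F/\mathcal F^+=\O$. Their common zero scheme is the intersection of $X$ with a contracted section, so it has length at most one. Thus $\mathcal N_0$ modulo torsion is $\O$ or $\O(-1)$. No graded piece has $H^1$, which contradicts (\ref{nonzero}) and proves the claim.

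Choose a line $L$ in the linear space $\P^{c-1}\subseteq\P^r$ defined by $H^0(\mathcal F^+)$. Its scheme-theoretic preimage in $Y$ is $\P^1\times L$. So $X\cap L\simeq\P(\coker\Phi)$ for a map
$$
\Phi\colon\O(-a)\oplus\O(-b)\longrightarrow\O^{\oplus2}.
$$
If $X\cap L$ is finite, it has length $a+b$, and $L$ is extremal. Otherwise $\P(\coker\Phi)\simeq L$ is a fiber or a section of $\P^1\times L\to\P^1$. A fiber would force the torsion sheaf $\coker\Phi$ to have length $2$ instead of $a+b$. So $L\subseteq X$ is a section of $t$. Restrict to $L$ the exact sequence
$$
0\longrightarrow N^*_{X/\P^r}(1)\longrightarrow t^*M\longrightarrow t^*\omega_{\P^1}\otimes\O_X(1)\longrightarrow0 .
$$
The last term restricts to $\O_L(-1)$. The forms in a fiber of $\O(-1)^{\oplus(e-1)}\subseteq M$ vanish on $L$ and on the ruling, and hence on the tangent space of $X$ where these meet. Therefore
$$
N^*_{X/\P^r}(1)|_L\simeq\O_L(1-a-b)\oplus\O_L(-1)^{\oplus(e-1)},
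$$
and $L$ is extremal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}$(b)$]
Necessity follows from Propositions \ref{irrational} and \ref{rational}. Conversely, $\I_X(\reg(X))$ is globally generated, so an extremal line forces $\reg(X)\ge d-e+1$. If $d=e+1$, then $\reg(X)\ge2$ because $X$ is non-degenerate. If $g=0$ and $d=e+2$, then $X$ is not linearly normal, so $\reg(X)\ge3$. In each case, part $(a)$ gives equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
If $X$ is not a scroll, then Corollary \ref{corB} and $e\ge3c_n+4$ give $\reg(X)\le d-e$. If $X$ is a scroll, apply Theorem \ref{thmC}.
\end{proof}

\end{document}
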